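\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{amsmath}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\mm{{\mathfrak m}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\LL{\Lambda}
\def\p{\partial}
\def\Br{\operatorname{Br}}
\def\grad{\operatorname{grad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{{\bf Fundamental groups of discriminant complements \\ in $\mu$-constant families}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1972 Brieskorn asked whether the local fundamental group of the complement to the discriminant of an isolated hypersurface singularity is constant along the $\mu$-constant stratum. L\"onne confirmed this for plane curves of multiplicity at most 3.

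We answer the question positively for all plane curve singularities, so that the group is an invariant of the topological type of the curve. We do the same for all semi-quasi-homogeneous singularities in any number of variables and for all superisolated surface singularities. We also show that the group of a Newton non-degenerate function depends only on its Newton diagram if the point $(1,\dots,1)$ is under the diagram. In all these cases a finer invariant, the braid monodromy group, is constant too.

The main tool is a Hartogs type theorem for the Lyashko-Looijenga map. It reduces the question to a construction of one deformation of the family in which no critical values collide. For arbitrary singularities in three or more variables the question stays open.
\end{abstract}

\medskip
The subject of this paper is the local fundamental group $\pi(f)$ of the complement to the discriminant in the base of a versal deformation of an isolated function singularity $f$. For a simple singularity this is the Artin group of the same name \cite{Br1}. Presentations were found by van der Lek for simple elliptic and cusp singularities \cite{vdL}, and by L\"onne for the Brieskorn-Pham polynomials \cite{Lo1}.

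Once a singularity has moduli, one has to know if the group depends on them. Pham discovered that the discriminant itself need not be topologically trivial along the $\mu$-constant stratum, already for the curves $x^3+sxy^6+y^9=0$ \cite{Ph}. Special members of a $\mu$-constant family may have decompositions which the other members do not have, and a generic plane section of their discriminant may have extra cusps and nodes. Each cusp or node gives a relation in $\pi(f)$. At the 1972 Carg\`ese conference, Brieskorn asked whether $\pi(f)$ is nevertheless constant along the stratum \cite{Br2}. The best result we are aware of is due to L\"onne \cite{Lo2}, who gave a positive answer for plane curves of multiplicity at most 3. He had earlier introduced the braid monodromy group of a singularity, which determines $\pi(f)$, and made conjectures implying that both groups are topological invariants \cite{Lo1}.

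Our approach comes from Goryunov's study of matrix singularities \cite{G}. There a deformation whose zero levels stay singular is controlled by the critical points {\em off\/} the zero level. Their number is read from the topology of that level by the theorem of L\^e and Siersma \cite{Le,S}. Their values form a Lyashko-Looijenga type map, whose differential is the evaluation of the deformation at the critical points. We use these two observations to split all members of a $\mu$-constant family simultaneously, with no collisions of critical values. Such a splitting is very far from being a generic section of the base, and the complement to the discriminant in it does not usually have the right fundamental group. We show that it still forces the constancy of $\pi(f)$.

\medskip
The paper is organised in the following way.

Section \ref{Sbm} recalls the braid monodromy group and expresses its constancy in terms of coverings. In Section \ref{Sh} we prove the Hartogs type theorem and derive from it a criterion for the constancy which is suitable for induction on the Milnor number.

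Section \ref{Scurves} contains the main result, Theorem \ref{Tcurves}. It answers Brieskorn's question for all plane curve singularities, that is, for all functions of corank at most 2.

The other sections are about higher dimensions. Section \ref{Ssqh} answers the question for all semi-quasi-homogeneous functions. Section \ref{Ssq} is devoted to linear families, with an application to Newton non-degenerate functions. Section \ref{Ssis} combines the earlier results to answer the question for superisolated surface singularities, whose $\mu$-constant strata may be singular.

\medskip
We do not settle the question for arbitrary singularities. The paper ends with a problem on splittings whose positive solution would do so.

\section{Braid monodromy groups}\label{Sbm}

Let $B\subset\CC^n$ be a closed ball or a finite disjoint union of closed balls. A {\em family\/} will mean a set of functions $F_\la$ holomorphic near $B$, depending holomorphically on a point $\la$ of a domain $\LL\subset\CC^N$, and having no critical points on $\p B$. All the $F_\la$ have the same number $\mu$ of critical points in $B$, counted with multiplicities. Only these critical points will be considered. For a deformation of a germ, $B$ is its Milnor ball.

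A family is {\em versal\/} if, for each $\la$, the velocities $\p F/\p\la_j$ span the direct sum of the local algebras of the critical points of $F_\la$. Near a compact part of its base, any family extends to a versal one by addition of small polynomials of degree at most $\mu$. The germ of a versal family at $\la$ is induced by a submersion from the product of $\cR$-miniversal deformations of the critical points of $F_\la$ (see \cite{AGV}).

Denote by $\Pi_\mu$ the space of monic polynomials of degree $\mu$ in one variable, and by $\Xi\subset\Pi_\mu$ the set of polynomials with multiple roots. The fundamental group of $\Pi_\mu\setminus\Xi$ is the braid group $\Br_\mu$. The {\em Lyashko-Looijenga map\/} \cite{L,Lya}
$$
\cL:\LL\to\Pi_\mu
$$
sends $\la$ to the polynomial whose roots are the critical values of $F_\la$. It is holomorphic. At a Morse critical point $p$, the critical value $v_p$ satisfies
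\begin{equation}\label{Edv}
\frac{\p v_p}{\p\la_j}=\frac{\p F}{\p\la_j}(p)\,.
\end{equation}
By Sard's theorem and (\ref{Edv}), addition of a generic linear form makes all critical points Morse and all critical values distinct.

The base of a versal family contains two hypersurfaces: the {\em discriminant\/} $\Sigma$ formed by the functions with critical value 0, and the {\em bifurcation diagram\/} $\Theta=\cL^{-1}(\Xi)$.

\begin{definition}{\em (cf. \cite{Lo1})
Let $V$ be a sufficiently small ball centred at a point $\la$ of the base of a versal family. The {\em braid monodromy group\/} $G_\la$ is the image of $\pi_1(V\setminus\Theta)$ in $\Br_\mu$ under $\cL$.

If $F_0=f$ has only one critical point, with value 0, we set $G(f)=G_0$ and $\pi(f)=\pi_1(V\setminus\Sigma)$, where $V$ is centred at $0$.}
\end{definition}

The group $G_\la$ is defined up to conjugacy. If $\la'\in V$, then a choice of a base point close to $\la'$ gives an inclusion $G_{\la'}\subset G_\la$. We say that {\em $G$ is constant along a map\/} $\psi:T\to\LL$ if, for each $t\in T$, the inclusion $G_{\psi(t')}\subset G_{\psi(t)}$ is an equality for all $t'$ close to $t$.

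This is a property of the family of functions $F_{\psi(t)}$ itself. Indeed, two versal families containing it are locally contained in a third, and all three map submersively to the same product of miniversal bases. Changes of coordinates in $\CC^n$, addition of constants and multiplication of the family by a non-zero number do not affect the property either.

\begin{definition}{\em
A singularity $f=F_0$ will be called {\em steady\/} if $G_\la=G_0$ for all points $\la$ of its $\mu$-constant stratum which are close to $0$.}
\end{definition}

A Morse point is steady since $\Br_1$ is trivial. For a steady singularity, the answer to Brieskorn's question is positive:

\begin{prop}\label{Pvk}
If $f=F_0$ is steady, then the natural homomorphism $\pi(F_\la)\to\pi(f)$ is an isomorphism for all $\la$ in the $\mu$-constant stratum close to $0$.
\end{prop}

{\em Proof.} Take the constant term for one of the deformation parameters. A generic line parallel to its axis meets $\Sigma$ at $\mu$ points, and the complement to these points has the free fundamental group of rank $\mu$. By the Zariski-van Kampen theorem (see Chapters 1 and 2 of \cite{Lo1}), $\pi(f)$ is the quotient of this free group by the relations $\beta(x)=x$, where $\beta\in G(f)$ acts by the Artin representation. Choose the line close to $\la$. Since $F_\la$ has the same Milnor number, the same line presents $\pi(F_\la)$, with $\beta$ running through $G_\la=G(f)$. \hfill{$\Box$}

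\medskip
The discriminant $\Sigma$ is a cylinder over the discriminant of a miniversal deformation of the hypersurface $f=0$. So it does not matter which of the two is used to define $\pi(f)$.

\bigskip
We now translate the constancy into the language of coverings. Let $E\to\Pi_\mu\setminus\Xi$ be any covering, possibly infinite. For an open set $W\subset\LL$, let $\cF_E(W)$ be the set of all continuous lifts to $E$ of the map $\cL:W\setminus\Theta\to\Pi_\mu\setminus\Xi$. This defines a sheaf of sets on $\LL$. Its stalk at $\la$ is $\cF_E(V)$, that is, the set of points of a fibre of $E$ fixed by $G_\la$.

A hypersurface does not disconnect a domain. Hence two sections of $\cF_E$, or of its pull-back, over a connected set coincide as soon as they have the same germ at one point.

\begin{lemma}\label{Lsheaf}
\begin{itemize}
\item[(a)] Let $T$ be locally connected. The group $G$ is constant along a continuous map $\psi:T\to\LL$ if and only if $\psi^{-1}\cF_E$ is locally constant for every $E$.
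\item[(b)] Assume $\la'$ is joined with the centre $\la$ of the small ball $V$ by a finite chain of holomorphic discs in $V$, along each of which $G$ is constant. Then $G_{\la'}=G_\la$.
\end{itemize}
\end{lemma}

{\em Proof.} The restriction map from $\cF_E(V)$ to the stalk at $\la'\in V$ is the inclusion of the fixed points of $G_\la$ into those of $G_{\la'}$. It is bijective for all $E$ if and only if $G_{\la'}=G_\la$, as the covering with the fibre $\Br_\mu/G_{\la'}$ shows. This gives the `only if' in (a).

The restriction maps form a morphism from the constant sheaf with the stalk $\cF_E(V)$ to $\cF_E|_V$, and it is bijective at $\la$. A morphism of locally constant sheaves on a connected space which is bijective at one point is bijective everywhere. This gives the `if' in (a) and, disc after disc, part (b). \hfill{$\Box$}

\medskip
Any two points of a connected analytic set are joined by a chain of holomorphic discs in it. Therefore, to show that $f$ is steady it is enough to check the constancy of $G$ along all one-parameter families in a neighbourhood of $f$ in its $\mu$-constant stratum. In such a family the critical point depends holomorphically on the parameter, and we will keep it at the origin.

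\section{A Hartogs type theorem}\label{Sh}

\subsection{Extension of sections}

The next lemma is a topological relative of classical results on coverings and envelopes of holomorphy (cf. \cite{Ke}). We derive it from Zariski's pencil argument.

\begin{lemma}\label{Lhart}
Let $\Delta=\{|u|<r\}$ be a disc and $A=\{r'<|u|<r\}$ an annulus. Let $T$ be a connected complex manifold, $T_1\subset T$ a non-empty open subset, and
$$
H=(A\times T)\cup(\Delta\times T_1)\,.
$$
Let $D\subset\Delta\times T$ be an analytic hypersurface. Then any section over $H\setminus D$ of a covering of $(\Delta\times T)\setminus D$ extends to the whole of $(\Delta\times T)\setminus D$.
\end{lemma}

{\em Proof.} Let $T^\circ$ be the set of all $t$ for which $\Delta\times\{t\}\not\subset D$. It is the complement to a proper analytic subset, and hence is connected. All points outside $D$ lie over $T^\circ$. An extension of the given section $\sigma$ over an open subset of $T^\circ$ is unique if it exists. So there is a largest open set $T'\subset T^\circ$ over which $\sigma$ extends, and it is not empty. We need to show that it is closed in $T^\circ$.

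Let $t\in T^\circ$ be in the closure of $T'$. Choose $\rho\in(r',r)$ and a ball $W\ni t$ so that $\{|u|=\rho\}\times W$ does not meet $D$. Set
$$
X=(\{|u|\le\rho\}\times W)\setminus D\,.
$$
The part of $D$ removed here is finite over $W$. Hence, over the complement $W'$ to a proper analytic subset of $W$, the space $X$ is a bundle of punctured discs with the section $u=\rho$. The fundamental group of this bundle maps onto $\pi_1(X)$. It is generated by the loops in one fibre and the loops in the section. The latter contract in $X$ since the section is defined over the entire ball $W$. Thus any fibre over $W'$ generates $\pi_1(X)$.

Take the fibre over a point $t'\in W'\cap T'$. The section $\sigma$ is defined on it, and therefore $\sigma(\rho,t')$ is fixed by $\pi_1(X)$. So this value extends to a section over $X$. The new section agrees with $\sigma$ on the connected set $X\cap(A\times W)$. Hence $W\subset T'$. \hfill{$\Box$}

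\begin{theorem}\label{Thart}
Let $F_{u,s}$ be a family parametrised by a bidisc centred at the origin. If $G$ is constant along the part $u\ne0$ of the bidisc, then it is constant along the axis $u=0$ near the origin.
\end{theorem}

{\em Proof.} We may assume that the bidisc is $\{|u|<2,\ |s|<2\}$ and that the family is given by a map $\varphi$ of the bidisc to the base $\LL\subset\CC^N$ of a versal family. Fix a covering $E$, a point $s_1$ with $|s_1|<1$, and a germ $\sigma$ of $\varphi^{-1}\cF_E$ at $(0,s_1)$. By Lemma \ref{Lsheaf}(a), it is enough to extend $\sigma$ to a section over the disc $\{u=0,\ |s|<1\}$.

The germ is represented by a section over a small bidisc around $(0,s_1)$. The inclusion of the part $u\ne0$ of the small bidisc into the part $u\neq0$ of the large one is a homotopy equivalence, and the sheaf is locally constant there. Hence $\sigma$ extends over all points with $u\ne0$. In particular, it is now defined on the compact set
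$$
K=\{|u|\le1,\ s=s_1\}\cup\{|u|=1,\ |s|\le1\}\,.
$$

Consider the map $\Phi(u,s,c)=\varphi(u,s)+c$, where $c\in\CC^N$ is small. It is a submersion. Therefore $D=\Phi^{-1}(\Theta)$ is a hypersurface, and sections of $\Phi^{-1}\cF_E$ over an open set are the lifts of $\cL\circ\Phi$ to $E$ over the complement to $D$ in this set.

A section of a sheaf over the compact set $K\times\{0\}$ extends to its neighbourhood. For small $\delta>0$, the neighbourhood contains the figure $H$ of Lemma \ref{Lhart} with $r'=1-\delta$, $r=1+\delta$ and
$$
T=\{|s|<1,\ |c|<\delta\},\qquad T_1=\{|s-s_1|<\delta,\ |c|<\delta\}\,.
$$
The lemma extends the section to $\Delta\times T$. It remains to restrict it to $u=c=0$. \hfill{$\Box$}

\subsection{Splittings}

In Theorem \ref{Thart}, the whole bidisc is allowed to lie in the bifurcation diagram. This makes induction possible.

\begin{definition}{\em
Let $f_s$, $s\in(\CC,0)$, be a $\mu$-constant family of germs. A {\em splitting\/} of it is a family $F_{u,s}$, $(u,s)\in(\CC^2,0)$, such that $F_{0,s}=f_s$ and all the functions $F_{u,s}$ with $u\ne0$ have the same number of distinct critical values. The critical points of these functions will be called the {\em fragments\/} of the splitting.}
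\end{definition}

We will use the theorem of Gabrielov, Lazzeri and L\^e (see \cite{Gab}): if all critical points of a small deformation of an isolated singularity have the same critical value, then there is only one such point.

\begin{theorem}\label{Tsplit}
If a $\mu$-constant family $f_s$ has a splitting all of whose fragments are steady, then $G$ is constant along $f_s$ near $s=0$.
\end{theorem}

{\em Proof.} Due to Theorem \ref{Thart}, it is enough to prove the following claim: {\em $G$ is constant along any family in which the number of distinct critical values is constant and all critical points are steady.}

The claim is local and, by Lemma \ref{Lsheaf}(b), we may assume that the family has one parameter $t\in(\CC,0)$. Replace $B$ by the union of small balls $B_1,\dots,B_k$ around the critical points of the function with $t=0$. The critical values do not split. Hence each $B_i$ contains exactly one critical point for all small $t$, and its Milnor number $\mu_i$ is constant.

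Suppose first that the $k$ critical values are distinct. Then, in the product of the $k$ miniversal bases, the complement to $\Theta$ is locally the product of the $k$ complements. So $G$ is the product of the braid monodromy groups of the critical points, lying in $\Br_{\mu_1}\times\dots\times\Br_{\mu_k}\subset\Br_\mu$. Each factor is constant by the steadiness.

In general, choose distinct numbers $c_1,\dots,c_k$ and add the constant $uc_i$ to the functions on $B_i$. For all small $(u,t)$ with $u\ne0$, the $k$ critical values are distinct, and therefore $G$ is constant along this part of the two-parameter family. Theorem \ref{Thart} gives the constancy for $u=0$. \hfill{$\Box$}

\section{Plane curves}\label{Scurves}

\begin{theorem}\label{Tcurves}
Every isolated function singularity of corank at most $2$ is steady. In particular, the group $\pi(f)$ of any plane curve singularity is constant along its $\mu$-constant stratum.
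\end{theorem}

Plane curve germs of the same topological type are joined by a chain of $\mu$-constant families obtained by varying their Puiseux coefficients. Hence we have

\begin{corollary}
The conjugacy class of $G(f)\subset\Br_\mu$ and the isomorphism class of $\pi(f)$ depend only on the topological type of a plane curve singularity $f=0$.
\end{corollary}

The splitting we are going to use translates the strict transforms of some of the branches on a partial resolution. This is the elementary move of A'Campo's construction of real morsifications \cite{AC}. Our task is to control the non-zero critical values uniformly in the family. We start with their limiting model.

\subsection{Products of linear functions}

Let $\e\in\{0,1,2\}$, and let $M$ be respectively the monomial $1$, $X^a$ or $X^aY^b$, with $a,b>0$. Take $r\ge1$ linear forms $\ell_1,\dots,\ell_r$ in $X,Y$ which are proportional neither to each other nor to the variables present in $M$. Assume $m=r+\e\ge3$, and set
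$$
\Psi_c=M\cdot\prod_{i=1}^r(\ell_i-c_i)\,,\qquad c\in\CC^r.
$$

\begin{lemma}\label{Llines}
For generic $c$, the $m$ lines forming the zero level of $\Psi_c$ have only double intersections, and $\Psi_c$ has exactly $\binom{m-1}{2}$ critical points off this level. These points are Morse, and their critical values are distinct.
\end{lemma}

{\em Proof.} For generic $c$, the $m$ lines and the line at infinity form a normal crossing divisor in $\PP^2$. The logarithmic form $d\log\Psi_c$ has non-zero residues along all its components. Hence, as a section of the logarithmic cotangent bundle, it has no zeros on the divisor. Its zero set is therefore compact and affine, that is, finite. The number of zeros counted with multiplicities is the second Chern number of the bundle. This is the Euler characteristic $1-m+\binom m2=\binom{m-1}2$ of the complement to the divisor.

If $r=1$, the number is 1 and the proof is over. Let $r\ge2$. The derivative of $d\log\Psi_c$ with respect to $c_i$ is $d\ell_i/(\ell_i-c_i)^2$, and these covectors span the cotangent plane. By Sard's theorem, all the zeros are non-degenerate for generic $c$. According to (\ref{Edv}),
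$$
\frac{\p\log v_p}{\p c_i}=-\frac1{\ell_i(p)-c_i}\,.
$$
If $v_p=v_q$ on an open set of values of $c$, then $\ell_i(p)=\ell_i(q)$ for all $i$, and so $p=q$. \hfill{$\Box$}

\medskip
It is important that the lemma requires no genericity of the forms $\ell_i$, since they will carry the moduli.

\subsection{Proof of Theorem \ref{Tcurves}}

Addition of squares of new variables does not change the Lyashko-Looijenga map. So we consider functions in two variables, and use induction on $\mu$. Let $f_s$ be a one-parameter $\mu$-constant family with $\mu\ge2$. By Theorem \ref{Tsplit}, it is enough to find a splitting whose fragments have Milnor numbers less than $\mu$.

\medskip
{\em The partial resolution.} A $\mu$-constant family of plane curves is equisingular: the minimal embedded resolutions of its members are obtained simultaneously, by blowing up sections over the $s$-axis (see \cite{GLS}, Section II.2). Since $\mu\ge2$, at least one blow-up is needed. Omit the last one, and denote by $Y_s\to\CC^2$ the composition of the others. Let $P=P_s\in Y_s$ be the centre omitted.

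Outside $P$, the total transform of the curve $f_s=0$ has normal crossings. At $P$ it is resolved by one blow-up. Hence it consists there of $m\ge3$ smooth pairwise transversal branches. Let $\e\le2$ of them be exceptional, and $r=m-\e\ge1$ be the strict transforms of branches of the curve. The case $\e=0$ occurs only if $Y_s=\CC^2$. We write
$$
f_s=g\cdot g_1\cdots g_r\,,
$$
where $g_1,\dots,g_r$ are equations of these $r$ branches. All the factors depend holomorphically on $s$.

For each of the $\e$ exceptional curves through $P$, choose a small disc meeting it transversally at a generic point and depending holomorphically on $s$. Let $e$ be an equation of the image of the union of these discs in $\CC^2$. If $\e=0$, set $e=1$.

The strict transforms of the curves $e=0$ and $g_i=0$ have the same intersection numbers with every exceptional curve in $Y_s$. The intersection matrix of the exceptional curves is non-degenerate. Therefore $e$ and $g_i$ vanish along each of these curves to the same order. Thus $\xi_i=g_i/e$ is holomorphic near $P$ and is a reduced equation of the $i$th branch there.

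\medskip
{\em The deformation.} Set
\begin{equation}\label{Esplit}
F_{u,s}=g\cdot\prod_{i=1}^r(g_i-uc_ie)\,.
\end{equation}
Choose coordinates $x,y$ at $P$, holomorphic in $s$, in which the exceptional curves through $P$ are coordinate axes. Near $P$,
$$
F_{u,s}=ge^r\prod_{i=1}^r(\xi_i-uc_i)\,,\qquad ge^r=({\rm unit})\cdot M(x,y)\,,
$$
where $M$ is a monomial as in Lemma \ref{Llines}. Let $\ell_i$ be the linear part of $\xi_i$ for $s=0$, and fix $c$ generic in the sense of the lemma. The function
\begin{equation}\label{Escale}
u^{-r-\deg M}F_{u,s}(uX,uY)
\end{equation}
is holomorphic in $(X,Y,u,s)$ for bounded $X,Y$ and small $u,s$. For $u=s=0$ it is a non-zero multiple of $\Psi_c$. Hence, for {\em all\/} small $(u,s)$ with $u\ne0$, the function $F_{u,s}$ has $\binom{m-1}2$ Morse critical points with distinct non-zero values. They are off the exceptional curves, and so are critical points on $\CC^2$.

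\medskip
{\em There are no other critical points off the zero level.} Let $C$ be the zero level of $F_{u,s}$ in the Milnor ball of $f_0$. By \cite{Le,S}, the sum of the Milnor numbers of the critical points off $C$ is $1-\chi(C)$.

Let $\rho$ be the number of branches of $f_0$. For $u=0$, the strict transform of $C$ in $Y_s$ consists of $\rho$ smooth discs. Those coming from $g$ do not move when we vary $u$. The other $r$ discs meet each other and the exceptional divisor only at $P$, and do not meet the discs of the first kind.

For small $u\ne0$, these $r$ discs stay smooth, and all their intersections stay near $P$, where the discs are given by $\xi_i=uc_i$. After the rescaling used in (\ref{Escale}), they are close to the lines $\ell_i=c_i$. So they have $\binom r2$ double points off the exceptional divisor, and meet the divisor at $\e r$ distinct points.

If $\e>0$, we obtain $C$ from its strict transform by gluing $\rho-r+\e r$ points into one, and
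$$
1-\chi(C)=1-\left(\rho-\binom r2-(\rho-r+\e r)+1\right)=\binom r2+(\e-1)r=\binom{m-1}2\,.
$$
If $\e=0$, then $\rho=r=m$ and $1-\chi(C)=1-r+\binom r2=\binom{m-1}2$ again.

Thus we have already found all critical points off $C$. The sum of the Milnor numbers of the critical points on $C$ is $\mu-\binom{m-1}2$, which is independent of $(u,s)$ and less than $\mu$. Therefore (\ref{Esplit}) is a splitting, and all its fragments are steady by induction. \hfill{$\Box$}

\section{Semi-quasi-homogeneous functions}\label{Ssqh}

Assign positive integer weights $w_1,\dots,w_n$ to the coordinates. A function is {\em semi-quasi-homogeneous\/} if it is the sum of a quasi-homogeneous polynomial $f^0$ of degree $d$ with an isolated critical point and of terms of higher degrees.

Consider the miniversal deformation of $f^0$ given by a monomial basis of its local algebra. By Varchenko's theorem \cite{V}, its $\mu$-constant stratum is the subspace on which the coefficients of all basic monomials of degrees less than $d$ vanish.

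\begin{theorem}\label{Tsqh}
Every semi-quasi-homogeneous singularity is steady.
\end{theorem}

{\em Proof.} Up to a constant factor, the quasi-homogeneous rescaling of the coordinates brings our function arbitrarily close to $f^0$ within the $\mu$-constant stratum. So, by Varchenko's theorem and the openness of versality, it is enough to consider one-parameter families $f_s$ of semi-quasi-homogeneous functions with fixed weights.

Let $f^0$ now be the principal part of $f_0$. Its gradient map is proper of degree $\mu$. Hence $f^0+\sum q_ix_i$ has $\mu$ Morse critical points with distinct values for generic $q\in\CC^n$. Set
$$
F_{u,s}=f_s+\sum_{i=1}^nq_iu^{d-w_i}x_i\,.
$$
The function $u^{-d}F_{u,s}(u^{w_1}x_1,\dots,u^{w_n}x_n)$ is holomorphic in $(x,u,s)$ and equals $f^0+\sum q_ix_i$ for $u=s=0$. So $F_{u,s}$ is a splitting with Morse fragments, and Theorem \ref{Tsplit} applies. \hfill{$\Box$}

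\begin{example}{\em
For Pham's family, the splitting is $x^3+sxy^6+y^9+q_1u^6x+q_2u^8y$. Together with the constant term it defines a family of surfaces in the base, on which the pull-backs of the discriminant are equisingular. Generic plane sections do not have this property.}
\end{example}

Semi-quasi-homogeneous functions with given weights and degree form a connected set. This yields

\begin{corollary}
The groups $G(f)$ and $\pi(f)$ of a semi-quasi-homogeneous function depend only on the ratios $w_i/d$. In particular, the presentation of $\pi(x_1^{a_1}+\dots+x_n^{a_n})$ obtained in \cite{Lo1} is valid for all semi-quasi-homogeneous functions with $w_i/d=1/a_i$, for example, for all ordinary multiple points.
\end{corollary}

\section{Linear families}\label{Ssq}

\subsection{Terms divisible by a square}

In the next construction we cannot locate the critical points. The absence of collisions will follow from formula (\ref{Edv}) and a rough estimate.

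\begin{prop}\label{Plin}
Let $f\in\cO_n$ have an isolated critical point, $x$ be a linear form, and $h\in\cO_n$. Assume there exist holomorphic vector fields $\theta_1,\dots,\theta_k$ such that the origin is the only common zero of the functions $\theta_if$ and, near the origin,
\begin{equation}\label{Edom}
\sum_i\left(|\theta_i(x^2h)|+|xh\,\theta_ix|\right)\le{\rm const}\cdot\sum_i|\theta_if|\,.
\end{equation}
Then $f_s=f+sx^2h$ is a $\mu$-constant family near $s=0$, and $G$ is constant along it.
\end{prop}

{\em Proof.} By (\ref{Edom}), the origin is the only critical point of $f_s$ in a fixed ball for all small $s$. So $\mu$ is constant. We will find a splitting with Morse fragments among the families
$$
F=f+h\cdot(sx^2+\alpha ux+\beta u^2)+u^{N+1}\ell\,.
$$
Here $\ell$ is a linear form, and $y=(\alpha,\beta,\ell)$ belongs to the unit polydisc. The integer $N$ is taken from the \L ojasiewicz inequality $\sum|\theta_if|\ge\kappa|x|^N$, $\kappa>0$.

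\medskip
{\em Position of the critical points.} For $x\ne0$,
$$
\theta_iF=\theta_if+\left(s+\frac{\alpha u}x+\frac{\beta u^2}{x^2}\right)\theta_i(x^2h)-\left(\frac{\alpha u}x+\frac{2\beta u^2}{x^2}\right)xh\,\theta_ix+u^{N+1}\theta_i\ell\,.
$$
Let $C\ge1$ be large, and $s$ and $u\ne0$ be small. If $|x|\ge C|u|$, then (\ref{Edom}) gives
$$
\sum|\theta_iF|\ge\tfrac12\kappa|u|^N-O(|u|^{N+1})>0\,.
$$
Thus $|x(p)|<C|u|$ at all critical points $p$ of $F$.

\medskip
{\em An inequality for the critical values.} Let $\delta(u,s,y)$ be the discriminant of the polynomial whose roots are the critical values of $F$. It is not identically zero due to the term with $\ell$. At a point with $\delta\ne0$, consider the difference $w=v_p-v_q$ of two critical values. The function $(x-x(p))(x-x(q))h$ vanishes at both $p$ and $q$. By (\ref{Edv}), this implies
$$
\frac{\p w}{\p s}=\frac{x(p)+x(q)}u\cdot\frac{\p w}{\p\alpha}-\frac{x(p)x(q)}{u^2}\cdot\frac{\p w}{\p\beta}\,.
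$$
Hence the components of the covector $\eta=dw$ satisfy
\begin{equation}\label{Econe}
|\eta_s|\le2C|\eta_\alpha|+C^2|\eta_\beta|\,.
\end{equation}

The same is true for conormals to the hypersurface $\delta=0$ at its smooth points with $u\ne0$. Indeed, let $z=0$ be its reduced local equation. The critical values are holomorphic functions of a root of $z$ and of the other local coordinates. One of their differences $w$ vanishes on $z=0$. Near a generic point of $z=0$ it is the product of $z^\nu$, $\nu>0$, and a unit. So $dz$ is the limit of $z\,dw/(\nu w)$, and it satisfies (\ref{Econe}).

\medskip
{\em The choice of $y$.} Write $\delta=u^j\delta'$, with $\delta'$ not divisible by $u$. If $\delta'(0,0,y)\ne0$ for some $y$, then this $y$ gives a splitting with Morse fragments, and Theorem \ref{Tsplit} finishes the proof.

Suppose $\delta'(0,0,y)\equiv0$. Near $s=0$ and a generic $y_0$, the function $\delta'(0,s,y)$ is a positive power of $s$ times a unit. So, near $(0,0,y_0)$, the set $\delta'=0$ is given by a reduced Weierstrass polynomial in $s$, all of whose roots vanish for $u=0$. After a small shift of $y_0$, the discriminant of this polynomial has no zeros off $u=0$. Therefore the roots are holomorphic functions $s=\sigma(t,y)$ of $y$ and of a root $t$ of $u$, and $\sigma(0,y)=0$.

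For $u\ne0$, the graphs of the roots are smooth pieces of the hypersurface $\delta=0$. The derivatives $\p\sigma/\p\alpha$ and $\p\sigma/\p\beta$ tend to zero with $u$. Hence the conormal $ds-d\sigma$ violates (\ref{Econe}), which is a contradiction. \hfill{$\Box$}

\subsection{Newton non-degenerate functions}

Let $\Gamma_+$ be a Newton polyhedron meeting all coordinate axes, and $f$ a function with this polyhedron which is non-degenerate in the sense of \cite{K}. Then, near the origin, every monomial $x^a$ with $a\in\Gamma_+$ satisfies
\begin{equation}\label{Enewton}
|x^a|\le{\rm const}\cdot\sum_i\left|x_i\,\p f/\p x_i\right|
\end{equation}
(see \cite{K,Y}). Call a monomial {\em square-free\/} if all its exponents are at most 1.

\begin{theorem}\label{Tnewton}
Assume two non-degenerate functions with the polyhedron $\Gamma_+$ have the same coefficients of all square-free monomials. Then their groups $G$ are conjugate and their groups $\pi$ are isomorphic. In particular, if $(1,\dots,1)\notin\Gamma_+$, both groups depend only on $\Gamma_+$.
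\end{theorem}

{\em Proof.} By finite determinacy, we may work with polynomials of a bounded degree. Fix the coefficients of the square-free monomials. The non-degenerate polynomials then form a Zariski open, and hence connected, subset $T$ of the space of the other coefficients.

Each of the other monomials has the form $x_j^2h$. By (\ref{Enewton}), Proposition \ref{Plin} applies to it at every point of $T$, with $x=x_j$ and $\theta_i=x_i\,\p/\p x_i$. So $G$ is constant along all coordinate lines in $T$. By Lemma \ref{Lsheaf}(b), it is constant along $T$. The claim about $\pi$ follows as in Proposition \ref{Pvk}.

Finally, if $(1,\dots,1)\notin\Gamma_+$, then $\Gamma_+$ contains no square-free monomials. \hfill{$\Box$}

\medskip
We do not claim that these functions are steady, since their $\mu$-constant deformations need not preserve the Newton polyhedron.

\section{Superisolated surface singularities}\label{Ssis}

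Expand a function on $(\CC^3,0)$ into homogeneous forms: $f=f_{(d)}+f_{(d+1)}+\dots$. It is {\em superisolated\/} if $f_{(d+1)}$ does not vanish at the singular points of the curve $Z=\{f_{(d)}=0\}\subset\PP^2$. In this case
\begin{equation}\label{Emu}
\mu(f)=(d-1)^3+\sum_{p\in Z}\mu(Z,p)\,.
\end{equation}
Luengo introduced these singularities in \cite{Lu} to show that a $\mu$-constant stratum may be singular.

\begin{lemma}\label{Lhigher}
The group $G$ is constant along any family of superisolated singularities with a fixed form $f_{(d)}$.
\end{lemma}

{\em Proof.} We first check that $|\grad f(q)|\ge\kappa|q|^d$ near the origin, with $\kappa>0$. Otherwise, $\grad f=o(|q|^d)$ along a sequence $q\to0$. Then $\grad f_{(d)}=O(|q|^d)$, and we may assume that the directions of the points $q$ tend to a singular point of $Z$. Near a singular point, an affine equation $g$ of $Z$ satisfies $g=o(|\grad g|)$. So $f_{(d)}=o(|q|^{d+1})$. The derivative of $f$ along the Euler field is therefore $(d+1)f_{(d+1)}+o(|q|^{d+1})$. This is of the exact order $|q|^{d+1}$, contrary to the choice of the sequence.

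Thus Proposition \ref{Plin} applies, with the coordinate vector fields as the $\theta_i$, to any linear form $x$ and any $h\in\mm^{d-1}$. The products $x^2h$ span $\mm^{d+1}$. By finite determinacy, finitely many of them are sufficient, and Lemma \ref{Lsheaf}(b) completes the proof. \hfill{$\Box$}

\begin{theorem}\label{Tsis}
Every superisolated surface singularity is steady.
\end{theorem}

{\em Proof.} Let $f_s$ be a one-parameter $\mu$-constant family with $f_0$ superisolated. By the theorem of Fern\'andez de Bobadilla and Pe\l ka \cite{FP}, the multiplicity is constant in any $\mu$-constant family. Hence $f_s=\phi_s+r_s$, where $\phi_s$ is a form of degree $d$ and $r_s\in\mm^{d+1}$. For small $s$, the function $f_s$ is superisolated too.

By (\ref{Emu}), the total Milnor number of the curve $Z_s=\{\phi_s=0\}$ is constant. So each singular point of $Z_0$ extends to a family $p(s)$ of singular points of $Z_s$ with a constant Milnor number. Choose a coordinate $z$ on $\CC^3$ which does not vanish at these points.

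\medskip
{\em Reduction to the case $r_s=z^{d+1}$.} Consider the functions
$$
\phi_s+t\,r_s+(1-t)z^{d+1}.
$$
For $s=0$, they are superisolated for all but finitely many $t$. Join $t=0$ and $t=1$ by a simple path $I$ avoiding the exceptional values. For a small disc $\Delta$ on the $s$-axis, we obtain a $\mu$-constant family of superisolated singularities over $\Delta\times I$.

Include it in a versal family. By Lemmas \ref{Lhigher} and \ref{Lsheaf}(a), the restriction of any sheaf $\cF_E$ to $\Delta\times I$ is constant on each fibre of the projection to $\Delta$. The projection is proper, with connected fibres, and so the restriction is the pull-back of its direct image. Hence the sheaves on $\Delta\times\{0\}$ and $\Delta\times\{1\}$ are isomorphic. Thus it is enough to consider $t=0$.

\medskip
{\em The splitting.} Set
$$
F_{u,s}=\phi_s+uz^d+z^{d+1}.
$$
Let $g_s(y)=\phi_s(y_1,y_2,1)$. The function $g_s$ has no critical points near $p(s)$ except $p(s)$ itself. Hence the projective curve $\phi_s+uz^d=0$ is smooth for all small $(u,s)$ with $u\ne0$. So the origin is a semi-quasi-homogeneous critical point of $F_{u,s}$, with Milnor number $(d-1)^3$ and value 0.

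Off the plane $z=0$, write points of $\CC^3$ as $(zy_1,zy_2,z)$. Then $F_{u,s}=z^d(g_s(y)+u+z)$, and its Jacobian ideal is generated by
$$
\p g_s/\p y_1\,,\qquad\p g_s/\p y_2\,,\qquad d\,(g_s+u)+(d+1)z\,.
$$
Therefore each point $y=p(s)$, $z=-du/(d+1)$ is critical, of corank at most 2 and with Milnor number $\mu(Z_s,p(s))$. All these points have the same non-zero critical value. By (\ref{Emu}), there are no other critical points near the origin.

So $F_{u,s}$ is a splitting. Its fragments are steady by Theorems \ref{Tsqh} and \ref{Tcurves}, and Theorem \ref{Tsplit} applies. \hfill{$\Box$}

\bigskip
What is missing for arbitrary singularities is a general construction of splittings.

\begin{problem}{\em
Does every one-parameter $\mu$-constant family with $\mu\ge2$ have a splitting with at least two distinct critical values?}
\end{problem}

All fragments of such a splitting have smaller Milnor numbers. By Theorem \ref{Tsplit} and induction, a positive solution would imply that all isolated hypersurface singularities are steady.

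\end{document}
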